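\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conjA}{\bf Conjecture A}
\newtheorem*{conjB}{\bf Conjecture B}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{theorem}{section} \numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Res}{\operatorname*{Res}}

\begin{document}
\title[A Verlinde formula for rational surfaces]
{A Verlinde formula for rational surfaces and G\"ottsche's conjectures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
G\"ottsche conjectured the structure of the generating functions for the $K$-theoretic
Donaldson invariants of rational surfaces, and he checked his conjecture for $\PP^2$ in
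degrees up to $11$. We find a closed formula for these invariants in terms of Ramanujan's
theta functions. It proves the conjecture for $\PP^2$ in every degree. For every rational
surface it gives the predicted denominator, the value $2^g$, the duality and the vanishing of
odd moments. The remaining prediction, that the numerator has nonnegative coefficients, is
false for a blowup of $\PP^2$ in twelve points.
\end{abstract}
\maketitle

\section{Introduction and statement of results}

Our subject is the analogue for rational surfaces of the Verlinde formula for rank two
bundles on a curve. To state it, we need Ramanujan's theta functions
\begin{gather*}
f(x,y):=\sum_{j\in\Z}x^{\frac{j(j+1)}2}y^{\frac{j(j-1)}2}=1+x+y+x^3y+xy^3+\cdots,\\
\varphi(q):=\sum_{j\in\Z}q^{j^2},\qquad \psi(q):=\sum_{j\ge0}q^{\frac{j(j+1)}2}.
\end{gather*}

Let $X$ be a smooth complex projective rational surface with canonical class $K$. For
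$a\in\Pic X$ put $\chi(a):=1+a\cdot(a-K)/2$ and $g(a):=1+a\cdot(a+K)/2$. We call an ample
class $\omega$ {\it admissible} if $\omega\cdot K<0$. Given $c_1\in\Pic X$ and
$d\equiv-c_1^2\pmod 4$, let $M_\omega(c_1,d)$ be the moduli space of $\omega$-semistable
rank two sheaves with first Chern class $c_1$ and $4c_2-c_1^2=d$. A line bundle $L$ with
$c_1\cdot L$ even determines a determinant line bundle $\mu(L)$ on this space. The
{\it $K$-theoretic Donaldson invariants} \cite{GNY} are the Euler
characteristics\footnote{A {\it wall of type $(c_1,d)$} is a hyperplane $\xi^\perp$, where
$\xi\in c_1+2\Pic X$ and $-d\le\xi^2<0$. The moduli space depends only on the chamber of
$\omega$. If $\omega$ lies on a wall, then we follow \cite{G} and average over the adjacent
chambers.}
$$
\chi_\omega(c_1,d):=\chi\big(M_\omega(c_1,d),\mu(L)\big).
$$

G\"ottsche \cite{G} computed their generating functions for $\PP^2$ and $L=nH$, where $H$
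is the class of a line and $n\le11$. They are rational functions, and the first numerators are:
\begin{displaymath}
\begin{array}{|c|l|}\hline
n& p_n(t)\\ \hline
1,2&1\\
3&1+t^2\\
4&1+6t^2+t^3\\
5&1+21t^2+20t^3+21t^4+t^6\\
6&1+56t^2+147t^3+378t^4+266t^5+148t^6+27t^7+t^8\\ \hline
\end{array}
\end{displaymath}
These data, together with Le Potier's strange duality, led him to two conjectures
\cite[Conjectures 1.4 and 1.7]{G}.

\begin{conjA}
Let $X=\PP^2$ and $L=nH$ with $n\ge1$. There is a $p_n\in\Z[t]$ for which
$P_n(\Lambda):=p_n(\Lambda^4)$ and $Q_n(\Lambda):=\Lambda^{n^2-1}P_n(1/\Lambda)$ have the
following properties.
\begin{enumerate}
\item $1+\binom{n+2}2\Lambda^4+\sum_{d>4}\chi_H(0,d)\Lambda^d
=P_n(\Lambda)/(1-\Lambda^4)^{\binom{n+2}2}$.
\item For odd $n$ we have $P_n=Q_n$. For even $n$ we have
$\sum_{d>0}\chi_H(H,d)\Lambda^d=Q_n(\Lambda)/(1-\Lambda^4)^{\binom{n+2}2}$.
\item $p_n(1)=2^{\binom{n-1}2}$.
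\item For odd $j\le n-3$, the coefficient of $h^j$ vanishes in $e^{-(n^2-1)h/2}P_n(e^h)$
and in $e^{-(n^2-1)h/2}Q_n(e^h)$.
\item The degree of $p_n$ is the largest integer less than $n^2/4$.
\end{enumerate}
\end{conjA}

\begin{conjB}
Let $\omega$ be admissible, let $L$ be sufficiently ample, and put $D:=L^2+8-K^2$. There are
$P_{c_1}\in\Lambda^{-c_1^2}\Z[\Lambda^{\pm4}]$ with the following
properties.\footnote{In \cite{G}, (5) is included in (1).}
\begin{enumerate}
\item The series $\sum_d\chi_\omega(c_1,d)\Lambda^d$ and
$P_{c_1}(\Lambda)/(1-\Lambda^4)^{\chi(L)}$ differ in only finitely many terms.
\item $P_{c_1}(1)=2^{g(L)}$.
\item $P_{c_1}(\Lambda)=\Lambda^DP_{L+K-c_1}(1/\Lambda)$.
\item If $j$ is odd and $L$ is sufficiently ample with respect to $j$, then the coefficient of
$h^j$ in $e^{-Dh/2}P_{c_1}(e^h)$ vanishes.
\item The coefficients of $P_{c_1}$ are nonnegative.
\end{enumerate}
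\end{conjB}

We settle both conjectures by computing the invariants. Put $N:=L-K$, and define
\begin{equation}\label{F}
\mathcal F_d(x,y):=\frac{f(x,y)^{N^2+d-2}}{f(-x,-y)^{d-2}}\cdot
\frac{\big(2\psi(xy)\big)^{K^2-N^2}}{\varphi(-xy)^4},
\end{equation}
\begin{equation}\label{V}
V_{c_1}(d):=\sum_{a+b=L}(-1)^{a\cdot c_1}\,
\big[\mathcal F_d(x,y)\big]_{x^{\chi(a)-1}y^{\chi(b)-1}}.
\end{equation}
The sum is over the finitely many ordered pairs of effective classes, with $0$ allowed, and
the bracket extracts a coefficient. Note that $V_{c_1}(d)$ is a polynomial in $d$.

\begin{theorem}\label{main}
Let $X$ be a rational surface, let $\omega$ be admissible, and let $L$ be nef with
$c_1\cdot L$ even. For all sufficiently large $d\equiv-c_1^2\pmod4$ we have
$$
\chi_\omega(c_1,d)=V_{c_1}(d).
$$
If $N^2\ge10$, then this holds for every $d>4$ such that no wall of type $(c_1,d)$ contains
$\omega$ or strictly separates $\omega$ from $N$.
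\end{theorem}

Let $\kappa(L)$ be the minimum of $\chi(L)$ and of the numbers $a\cdot b$, where $L=a+b$ with
$a$ and $b$ effective and nonzero.

\begin{theorem}\label{thmB}
Suppose that $L$ is nef and big, that $\chi(L)\ge1$, and that $N^2\ge10$. Then
\begin{equation}\label{P}
P_{c_1}(\Lambda):=(1-\Lambda^4)^{\chi(L)}
\sum_{\substack{d\ge0\\ d\equiv-c_1^2\ (4)}}V_{c_1}(d)\Lambda^d
\end{equation}
is a polynomial of degree at most $D$ with integer coefficients. It satisfies parts (1), (2)
and (3) of Conjecture B, and it satisfies part (4) for all odd $j<\kappa(L)$.
\end{theorem}

\begin{theorem}\label{thmA}
Conjecture A is true for every $n\ge1$.
\end{theorem}

\begin{theorem}\label{counter}
Part (5) of Conjecture B is false. There is a blowup $X$ of $\PP^2$ in twelve points, with an
ample class $A$, such that for $c_1=K$ and every $L=2lA$ with $l\ge1$, no Laurent polynomial
satisfies both (1) and (5).
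\end{theorem}

\begin{remark}
We will see that $\kappa(L)>j$ once $\chi(L)>j$ and $L\cdot C>2j$ for all curves $C$. We have
$\kappa(nH)=n-1$ on $\PP^2$ for $n\ge2$, and $\kappa=n$ in bidegree $(n,n)$ on
$\PP^1\times\PP^1$. This covers the ranges predicted in \cite{G}. The class $A$ in
Theorem~\ref{counter} has $A\cdot K>0$. We do not decide whether nonnegativity holds when
$L\cdot K<0$, and in particular whether it holds for the $p_n$.
\end{remark}

The strongest earlier results known to us are those of G\"ottsche \cite{G}, which build on
work of Abe \cite{Abe} and of G\"ottsche and Yuan \cite{GY}. For $\PP^2$, for
$\PP^1\times\PP^1$, and for blowups of $\PP^2$ with suitable polarizations, he proved
rationality with an undetermined power of $1-\Lambda^4$ as denominator. He verified the
conjectures by computer in finitely many degrees.

Our proof rests on an idea of Malmendier and Ono \cite[Theorem 3.2]{MO}. They showed that the
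Moore-Witten \cite{MW} $u$-plane integrals of $\PP^2$ are unchanged when one mock modular form
is exchanged for another with the same shadow. The reason is that the error is the constant
term of a weakly holomorphic modular form of weight 2. We make an exchange of the same kind.
The $K$-theoretic invariant is the constant term of a series $I(\tau)$. We find a second series
$-B(\tau)$ with the same failure of modularity, whose constant term vanishes for large $d$.
The weight 2 form $I+B$ can now have a nonzero constant term at a second cusp, and that term
gives (\ref{V}).

We also use ideas from elsewhere. Indefinite theta functions, and the comparison of their
cusps, were applied to Donaldson invariants by G\"ottsche and Zagier \cite{GZ}. The link
between Appell-Lerch sums and Fourier coefficients of meromorphic Jacobi forms is due to Zwegers
\cite{Zw} (see also \cite{DMZ}). Kim, Manschot, Moore, Tao and Zhang \cite{KMMTZ} studied the
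$K$-theoretic $u$-plane integral and its cusps by physical methods. The terms of (\ref{V}) with
$a=0$ or $b=0$ resemble the formula conjectured in \cite{GKW} for surfaces with $p_g>0$. The
wall used in Theorem~\ref{counter} was studied by Coskun and Huizenga \cite{CH}.

Section~\ref{appell} constructs the weight 2 form. Section~\ref{don} combines it with the
wall-crossing and blowup formulas of \cite{GNY} to prove the four theorems, and ends with
numerical examples.

\section{Certain Appell-Lerch sums}\label{appell}

From now on $L$ is nef and $c_1\cdot L$ is even. Whenever the series of this section are used,
we assume that $d\equiv-c_1^2\pmod4$ and $N^2+d\ge2$. Congruences between classes are taken
modulo $2\Pic X$, and $\sgn(0):=0$. The lattice $\Pic X$ is unimodular of rank $\rho=10-K^2$,
and $\xi^2\equiv\xi\cdot K\pmod2$. Let $\mathcal C$ be the component of $\{J^2>0\}$ in
$\Pic X\otimes\mathbb R$ which contains the ample classes. If $J\in\mathcal C$, then by the
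Hodge index theorem $-\xi^2$ grows quadratically on every slab $|\xi\cdot J|\le C$, locally
uniformly in $J$. Hence theta series over slabs converge.

Put $q:=e^{2\pi i\tau}$ and $\zeta:=e^{2\pi iz}$, where $\im\tau>0$. The Jacobi theta functions are
\begin{align*}
\vartheta_1(z)&=iq^{\frac18}\zeta^{-\frac12}f(-\zeta,-q/\zeta),&
\vartheta_2(z)&=q^{\frac18}\zeta^{-\frac12}f(\zeta,q/\zeta),\\
\vartheta_3(z)&=f(q^{\frac12}\zeta,q^{\frac12}/\zeta),&
\vartheta_4(z)&=f(-q^{\frac12}\zeta,-q^{\frac12}/\zeta),
\end{align*}
and we write $\vartheta_j:=\vartheta_j(0)$. For $\xi,c\in\Pic X$ let
$T^c_\xi(\tau,z):=i^{\xi\cdot c}q^{-\xi^2/8}\zeta^{\xi\cdot N/2}$. Define
$$
\Phi:=\frac{\vartheta_4(z)^{N^2+d-2}}{\vartheta_1(z)^{d-2}}\cdot
\frac{\vartheta_4^{K^2-N^2}}{\vartheta_2^2\vartheta_3^2},\qquad
\Phi^*:=\frac{\vartheta_2(z)^{N^2+d-2}}{\vartheta_1(z)^{d-2}}\cdot
\frac{\vartheta_2^{K^2-N^2}}{\vartheta_4^2\vartheta_3^2}.
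$$
Their poles in $z$ lie in $\Z+\tau\Z$. The classical inversion formulas give
\begin{equation}\label{SPhi}
\Phi(-1/\tau,z/\tau)=i^{d-2}(-i\tau)^{\frac{K^2}2-2}e^{\pi iN^2z^2/\tau}\,\Phi^*(\tau,z).
\end{equation}
Put $t_\xi:=T_\xi^K\Phi$ for $\xi\equiv c_1$, and $t^*_\xi:=T^{c_1}_\xi\Phi^*$ for $\xi\equiv K$.

\begin{lemma}\label{terms}
The following are true.
\begin{enumerate}
\item Let $u:=\zeta$ and $v:=q^{1/2}/\zeta$. Then
$4t_\xi=i^{\xi\cdot K+2-d}\,u^{-j_1}v^{-j_2}\,\mathcal G(u,v)$, where
$$
j_1:=\frac{\xi^2-2\xi\cdot N-d+4}4,\qquad j_2:=\frac{\xi^2+d}4
$$
are integers, and where $\mathcal G\in\Z[[u,v]]$ is congruent to
$(1-u)^{2-d}(1-v)^{N^2+d-2}$ modulo $uv$.
\item Let $x:=q/\zeta$ and $y:=\zeta$. If $\xi=2a-K$ and $b=L-a$, then
$$
t^*_\xi=i^{2-d-c_1\cdot K}(-1)^{a\cdot c_1}\,x^{1-\chi(a)}y^{1-\chi(b)}\,\mathcal F_d(x,y).
$$
\item We have $t_\xi(z+1)=t_\xi(z)$ and $t_\xi(z+\tau)=t_{\xi-2N}(z)$, and likewise for $t^*$.
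Moreover, $t_{-\xi}(-z)=t_\xi(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\vartheta_2=2q^{1/8}\psi(q)$, $\vartheta_3=\varphi(q^{1/2})$ and
$\vartheta_4=\varphi(-q^{1/2})$. Substitution gives (1), with
$$
\mathcal G=\frac{f(-v,-u^2v)^{N^2+d-2}}{f(-u,-uv^2)^{d-2}}\cdot
\frac{\varphi(-uv)^{K^2-N^2}}{\psi(u^2v^2)^2\varphi(uv)^2}.
$$
Since $\vartheta_3\vartheta_4=\varphi(-q)^2$, we also have
$\Phi^*=i^{2-d}q^{K^2/8}\zeta^{-N^2/2}\mathcal F_d(x,y)$. Now (2) follows from
$(K^2-\xi^2)/8=1-\chi(a)$ and $(\xi-N)\cdot N/2=\chi(a)-\chi(b)$.

The period $1$ is visible in (1) and (2). The shift $z\mapsto z+\tau$ multiplies $\Phi$ by
$(-1)^{N^2}q^{-N^2/2}\zeta^{-N^2}$ and $\Phi^*$ by $(-1)^dq^{-N^2/2}\zeta^{-N^2}$. It sends
$T^c_\xi$ to $(-1)^{N\cdot c}q^{N^2/2}\zeta^{N^2}T^c_{\xi-2N}$. The signs cancel, because
$N\cdot K\equiv N^2$ and $N\cdot c_1\equiv K\cdot c_1\equiv d\pmod 2$. Finally,
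$(\xi,z)\mapsto(-\xi,-z)$ multiplies both $T^K_\xi$ and $\Phi$ by $(-1)^d$.
\end{proof}

We write $\int G$ for the integral of a $1$-periodic function $G(z)$ from $z_1$ to $z_1+1$,
where $0<\im z_1<\im\tau$. For $J\in\mathcal C$ put
$$
e^J(\xi):=\tfrac12\big(\sgn(\xi\cdot J)+\sgn((2N-\xi)\cdot J)\big).
$$
This function is supported on a slab, and so we may define
\begin{equation}\label{B}
B(\tau):=\int\sum_{\xi\equiv c_1}e^J(\xi)\,t_\xi,\qquad
B^*(\tau):=\int\sum_{\xi\equiv K}e^J(\xi)\,t^*_\xi.
\end{equation}

\subsection{A modular form of weight 2}\label{ruled}
Suppose in this subsection that $X\to\PP^1$ is a morphism with general fibre $\PP^1$, and that
the fibre class $F$ has $c_1\cdot F$ odd. Then $F$ is primitive and nef, $F^2=0$,
$F\cdot K=-2$, and $m:=N\cdot F>0$. Fix $J\in\mathcal C$. For $c,c'\in\Pic X$ we define the
Appell-Lerch sum
$$
\Theta_{c,c'}(\tau,z):=\sum_{\substack{\xi\equiv c\\ 0\le\xi\cdot J<2F\cdot J}}
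\frac{T^{c'}_\xi}{1-r_\xi}-\frac12\sum_{\substack{\xi\equiv c\\ \xi\cdot J=0}}T^{c'}_\xi,
$$
where $r_\xi:=T^{c'}_{\xi+2F}/T^{c'}_\xi=(-1)^{c'\cdot F}q^{-\xi\cdot F/2}\zeta^m$. It is
meromorphic in $z$, with at most simple poles at the points $z_0$ such that
\begin{equation}\label{poles}
2mz_0=k\tau-k',\qquad k\in c\cdot F+2\Z,\quad k'\in c'\cdot F+2\Z.
\end{equation}
Put $s:=2m\im z/\im\tau$, so that $|r_\xi|=e^{\pi(\xi\cdot F-s)\im\tau}$. If
$s\notin c\cdot F+2\Z$, then expanding the geometric series gives
\begin{equation}\label{series}
\Theta_{c,c'}=\sum_{\xi\equiv c}\tfrac12\big(\sgn(\xi\cdot J)-\sgn(\xi\cdot F-s)\big)T^{c'}_\xi,
\end{equation}
with absolute and locally uniform convergence.

\begin{lemma}\label{Slaw}
The following function of $z$ is entire:
$$
\Theta_{c,c'}(-1/\tau,z/\tau)-
i^{1+c\cdot c'}(-i\tau)^{\frac\rho2}e^{-\pi iN^2z^2/\tau}\,\Theta_{c',c}(\tau,z).
$$
\end{lemma}

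\begin{proof}
The lattice $F^\perp/F$ is negative definite and unimodular of rank $\rho-2$. For
$w\in F^\perp\otimes\mathbb C$ put
$\theta(\tau,w):=\sum_{\lambda\in F^\perp/F}e^{-\pi i\tau\lambda^2+2\pi i\lambda\cdot w}$.
Poisson summation gives
$$
\theta(-1/\tau,w/\tau)=(-i\tau)^{\frac\rho2-1}e^{-\pi iw^2/\tau}\theta(\tau,w).
$$

The two terms in the lemma have the same set of possible poles, and we let $z_0$ be one of them.
Changing $c$ or $c'$ by an element of $2\Pic X$ multiplies both terms by the same sign. Since
$F$ is primitive, we may therefore assume that $w:=z_0N+\frac c2-\frac{\tau c'}2$ is orthogonal
to $F$. The summands of $\Theta_{c',c}$ which are singular at $z_0$ have $\xi=c'+2\lambda$, with
one $\lambda$ in each class of $F^\perp/F$. Hence
\begin{equation}\label{res}
\Res_{z=z_0}\Theta_{c',c}(\tau,z)=-\frac1{2\pi im}\,T^c_{c'}(\tau,z_0)\,\theta(\tau,w).
\end{equation}
We apply the same formula to $\Theta_{c,-c'}=(-1)^{c\cdot c'}\Theta_{c,c'}$ at the point
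$(-1/\tau,z_0/\tau)$. The associated vector is $w/\tau$, and so
$$
\Res_{z=z_0}\Theta_{c,c'}(-1/\tau,z/\tau)=
-\frac{\tau}{2\pi im}\,T^{c'}_c(-1/\tau,z_0/\tau)\,\theta(-1/\tau,w/\tau).
$$
Expanding $w^2$ shows that
$$
T^{c'}_c(-1/\tau,z_0/\tau)\,e^{-\pi iw^2/\tau}
=i^{c\cdot c'}e^{-\pi iN^2z_0^2/\tau}\,T^c_{c'}(\tau,z_0).
$$
As $\tau=i(-i\tau)$, the two residues in the lemma cancel.
\end{proof}

Now put $\Psi:=\Theta_{c_1,K}\Phi$ and $\Psi^*:=\Theta_{K,c_1}\Phi^*$, and define
$$
I(\tau):=2\pi i\Res_{z=0}\Psi,\qquad I^*(\tau):=2\pi i\Res_{z=0}\Psi^*.
$$
We denote the constant term of a Fourier series by $[\,\cdot\,]_{q^0}$.

\begin{theorem}\label{weight2}
The function $I+B$ is a weakly holomorphic modular form of weight $2$ on $\Gamma^0(2)$, and
$$
2\,[I+B]_{q^0}=-i^{c_1\cdot K+d}\,[I^*+B^*]_{q^0}.
$$
\end{theorem}

\begin{proof}
By Lemma~\ref{terms} (3) and (\ref{series}), the function $\Psi$ has period $1$, and
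$$
\Psi(z)-\Psi(z-\tau)=\sum_{\xi\equiv c_1}e^J(\xi)\,t_\xi(z).
$$
Since $c_1\cdot F$ is odd, none of the points (\ref{poles}) lies in $\Z+\tau\Z$. Thus the
residue of $\Psi$ at such a point depends only on its class modulo $\Z+\tau\Z$. We integrate
$\Psi$ around a period parallelogram with upper side $[z_1,z_1+1]$, and we obtain
\begin{equation}\label{U}
U:=I+B=-2\pi i\sum_{z_0}\Res_{z=z_0}\Psi.
\end{equation}
Here $z_0$ runs over the $m^2$ classes of points (\ref{poles}). The same argument applies to
$U^*:=I^*+B^*$ and $\Psi^*$.

By (\ref{res}), both $U$ and $U^*$ are finite sums of quotients of theta values at torsion
points, with nowhere vanishing denominators. Hence they are holomorphic, and they grow at most
exponentially as $\im\tau\to\infty$. Lemma~\ref{terms} (1) and (2) show that $U$ has period $2$
and that $U^*$ has period $1$.

Since $\frac\rho2+\frac{K^2}2-2=3$, Lemma~\ref{Slaw} and (\ref{SPhi}) show that
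$$
\Psi(-1/\tau,z/\tau)-i^{c_1\cdot K+d}\tau^3\Psi^*(\tau,z)
$$
is holomorphic away from $\Z+\tau\Z$. Taking residues in (\ref{U}) gives
$$
U(-1/\tau)=i^{c_1\cdot K+d}\tau^2U^*(\tau).
$$
Therefore $U(\tau)d\tau$ is invariant under
$\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$, which together with $-1$ generate
$\Gamma^0(2)$. It defines a meromorphic differential on the compact modular curve. Its only
possible poles are the cusp $\infty$, of width $2$, and the cusp $0$, of width $1$. The sum of
its residues is zero, and this is the stated identity.
\end{proof}

\section{$u$-plane integrals, $K$-theoretic Donaldson invariants and the proofs}\label{don}

We return to an arbitrary rational surface. For $\xi\equiv c_1$ and $J\in\mathcal C$ define
\begin{gather*}
\delta_\xi(d):=4\Big[2\pi i\Res_{z=0}t_\xi\Big]_{q^0},\qquad
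\beta_\xi(d):=4\Big[\int t_\xi\Big]_{q^0},\\
\BB^J(d):=2\,[B]_{q^0}=\frac12\sum_{\xi\equiv c_1}e^J(\xi)\beta_\xi(d).
\end{gather*}
We use two results of G\"ottsche, Nakajima and Yoshioka.

\begin{theorem}[\cite{GNY}]\label{GNYthm}
Let $\omega$ and $\omega'$ be admissible classes which lie on no wall of type $(c_1,d)$.
\begin{enumerate}
\item If $c_1\not\equiv0$, then
$$
\chi_\omega(c_1,d)-\chi_{\omega'}(c_1,d)=
\sum_{\substack{\xi\equiv c_1\\ \xi\cdot\omega>0>\xi\cdot\omega'}}\delta_\xi(d).
$$
\item Assume that $c_1\not\equiv0$ or that $d>4$. Let $E$ be the exceptional class of a point
blowup of $X$, and let $\epsilon\in\{0,1\}$. For the pullback of $L$ and small $t>0$ we have
$\chi_{\omega-tE}(c_1+\epsilon E,d+\epsilon)=\chi_\omega(c_1,d)$.
\end{enumerate}
\end{theorem}

Part (2) is \cite[Corollary 1.8]{GNY}, as restated in \cite[Lemma 2.4]{G}. Part (1) combines
Proposition 2.11, Corollary 4.2, Theorem 4.3 and Section 4.4 of \cite{GNY}. Those results apply
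to ``good'' walls, and a wall which contains an admissible class is good. In the form given in
\cite[Section 3.2]{GY}, the wall-crossing term is the coefficient of $q^0\Lambda^d$ in
$$
4\Lambda^2\,T^K_\xi\cdot\frac{\vartheta_4(z)^{N^2}\vartheta_4^{K^2-N^2}}{\vartheta_2^2\vartheta_3^2}
\cdot2\pi i\,\Lambda\frac{\partial z}{\partial\Lambda},
\qquad\text{where }\Lambda=\frac{\vartheta_1(z)}{\vartheta_4(z)}.
$$
Writing the coefficient of $\Lambda^d$ as a residue in $z$ gives our $\delta_\xi(d)$.

The next lemma collects the elementary properties of these numbers. The bound which it gives for
the wall-crossing terms goes back to \cite{GY}.

\begin{lemma}\label{beta}
The following are true.
\begin{enumerate}
\item We have $\beta_\xi(d)=i^{\xi\cdot K+2-d}\,[\mathcal G]_{u^{j_1}v^{j_2}}$. In particular,
if $\beta_\xi(d)\ne0$, then
\begin{equation}\label{range}
-\xi^2\le d\le\xi^2-2\xi\cdot N+4.
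\end{equation}
\item We have $\beta_{2N-\xi}=\beta_\xi$ and $\delta_\xi=\beta_{-\xi}-\beta_\xi$. If
$\delta_\xi(d)\neq0$, then $d\ge3$ and $-\xi^2\le d\le\xi^2+2|\xi\cdot N|+4$.
\item For $J,J'\in\mathcal C$ we have
$$
\BB^{J'}(d)-\BB^J(d)=\frac14\sum_{\xi\equiv c_1}
\big(\sgn(\xi\cdot J)-\sgn(\xi\cdot J')\big)\delta_\xi(d).
$$
\item Suppose that $N\in\mathcal C$, $N^2\ge10$ and $d>4-N^2$. Then $\BB^N(d)=0$ if $d<0$, $d=3$
or $d>4$. For $X=\PP^2$, $c_1=0$ and $d\in\{0,4\}$ we have $\BB^N(d)=\frac12\beta_0(d)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Lemma~\ref{terms} (1), on taking $0<\im z_1<\frac12\im\tau$.

By Lemma~\ref{terms} (3) we have $t_{2N-\xi}(\tau-z)=t_\xi(z)$, and so
$\beta_{2N-\xi}=\beta_\xi$. The number $2\pi i\Res_{z=0}t_\xi$ is the integral of $t_\xi$ over a
period just below the real axis, minus $\int t_\xi$. The first of these integrals equals
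$\int t_{-\xi}$. For $d\le2$ there is no pole at $z=0$. This proves (2).

The function $\varepsilon(\xi):=\sgn(\xi\cdot J)-\sgn(\xi\cdot J')$ is odd. Walls are locally
finite in $\mathcal C$, so it vanishes on all but finitely many $\xi$ with $\xi^2\ge-d$. By (2),
$$
\BB^J-\BB^{J'}=\tfrac12\sum\varepsilon(\xi)\beta_\xi=-\tfrac14\sum\varepsilon(\xi)\delta_\xi.
$$

For (4), we use the symmetry $\xi\mapsto2N-\xi$ to write $\BB^N$ as the sum of the $\beta_\xi$
with $0\le p:=\xi\cdot N\le N^2$, where the terms with $p=0$ or $p=N^2$ have weight $\frac12$.
If $\beta_\xi(d)\neq0$, then (\ref{range}) and the Hodge index theorem give
$p-2\le\xi^2\le p^2/N^2$. Thus $p(N^2-p)\le2N^2$, and so $p\le2$ or $p\ge N^2-2$.

In the second case $(\xi-N)^2\le4/N^2<1$. Then (\ref{range}) gives
$d\le(\xi-N)^2+4-N^2\le4-N^2$, which is excluded. In the first case $\xi^2\le0$, so
$0\le d\le\xi^2-2p+4\le4$. For $d=3$ we would need $-1\le\xi^2\le0$, which contradicts
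$\xi^2\equiv-d\pmod4$. On $\PP^2$, the condition $0\le p\le2$ forces $\xi=0$.
\end{proof}

We now evaluate the constant term at the second cusp.

\begin{lemma}\label{cusp}
Let $J\in\mathcal C$ be nef with $J\cdot K<0$.
\begin{enumerate}
\item We have $V_{c_1}(d)=-i^{c_1\cdot K+d}\,[B^*]_{q^0}$.
\item Blow up a point, pull back $L$ and $J$, and replace $(c_1,d)$ by
$(c_1+\epsilon E,d+\epsilon)$ with $\epsilon\in\{0,1\}$. If $N^2+d\geq2$ still holds, then
$V_{c_1}(d)$ and $\BB^J(d)$ are unchanged.
\item In the situation of Section~\ref{ruled} we have
\begin{equation}\label{ruledformula}
V_{c_1}(d)-\BB^J(d)=\frac14\sum_{\xi\equiv c_1}
\big(\sgn(\xi\cdot J)-\sgn(\xi\cdot F)\big)\delta_\xi(d).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\xi=2a-K$ and $b=L-a$, so that $2N-\xi=2b-K$. If $\chi(a)\ge1$, then $a$ or $K-a$ is
effective by Riemann-Roch. In the first case $\xi\cdot J>0$, and in the second case
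$\xi\cdot J<0$.

(1) By Lemma~\ref{terms} (2), the class $\xi$ contributes to $-i^{c_1\cdot K+d}[B^*]_{q^0}$ the
amount
$$
e^J(\xi)(-1)^{a\cdot c_1}[\mathcal F_d]_{x^{\chi(a)-1}y^{\chi(b)-1}}.
$$
This vanishes unless $\chi(a)\ge1$ and $\chi(b)\ge1$. The classes $K-a$ and $K-b$ cannot both be
effective, since $(2K-L)\cdot J<0$. So for such pairs $e^J(\xi)=1$ if $a$ and $b$ are both
effective, and $e^J(\xi)=0$ otherwise.

(2) On the blowup, $K$ and $N$ become $K+E$ and $N-E$. The weight $e^J(\xi+\gamma E)$ does not
depend on $\gamma$. Summing over $\gamma$ multiplies $\sum e^J(\xi)T^K_\xi$ by
$$
\sum_{\gamma\equiv\epsilon\ (2)}i^{-\gamma}q^{\gamma^2/8}\zeta^{\gamma/2},
$$
which is $\vartheta_4(z)$ for $\epsilon=0$ and $\vartheta_1(z)$ for $\epsilon=1$. The function
$\Phi$ is divided by the same factor. Likewise, $\sum e^J(\xi)T^{c_1}_\xi$ is multiplied by
$\vartheta_2(z)$ or $\vartheta_1(z)$, and $\Phi^*$ is divided by that factor. Hence $B$ and $B^*$
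are unchanged, and so is $c_1\cdot K+d$. Now apply (1).

(3) The expansion (\ref{series}) of $\Theta_{c_1,K}$ is valid near $z=0$. It shows that the right
side of (\ref{ruledformula}) is a finite sum, equal to the $u$-plane integral $2[I]_{q^0}$. By
Theorem~\ref{weight2} and (1), it remains to prove that $[I^*]_{q^0}=0$.

Take $z$ near $0$ with $0<s<2$, and expand $\Psi^*$ by (\ref{series}). Suppose that
$\chi(a)\ge1$. As $F$ is nef and $F\cdot K=-2$, we have $\xi\cdot F\ge2$ if $a$ is effective, and
$\xi\cdot F\le-2$ if $K-a$ is effective. In both cases the coefficient of $t^*_\xi$ is zero. If
$\chi(a)\le0$, then $t^*_\xi=O(q)$ by Lemma~\ref{terms} (2). Thus $[\Psi^*]_{q^0}$ vanishes for
these $z$. It is holomorphic in a punctured disc about $z=0$, so it vanishes identically, and so
does its residue.
\end{proof}

These lemmas lead to an exact formula in every admissible chamber.

\begin{theorem}\label{exact}
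Suppose that $\omega$ is admissible and lies on no wall of type $(c_1,d)$, and that
$d\ge3-N^2$. If $c_1\equiv0$, then assume also that $d\notin\{0,4\}$. Then
$$
\chi_\omega(c_1,d)=V_{c_1}(d)-\BB^\omega(d),
$$
where the left side is $0$ for $d<0$.
\end{theorem}

\begin{proof}
Resolve a birational map $X\dashrightarrow\PP^2$, and then blow up one more general point. We
obtain a composite of point blowups $\sigma\colon\widehat X\to X$. Let $E_1,\dots,E_r$ be the
total transforms of the exceptional curves. The surface $\widehat X$ is ruled with fibre class
$F=H-E_r$. Put $\epsilon_i:=1$ for $i<r$, and choose $\epsilon_r\in\{0,1\}$ so that
$\widehat c_1:=c_1+\sum\epsilon_iE_i$ has odd degree on $F$. With $\widehat d:=d+\sum\epsilon_i$
and $\widehat N:=N-\sum E_i$, we have $\widehat N^2+\widehat d\ge N^2+d-1\ge2$.
Lemma~\ref{cusp} (2) and (3) give
\begin{equation}\label{hat}
V_{c_1}(d)-\BB^\omega(d)=\frac14\sum_{\xi\equiv\widehat c_1}
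\big(\sgn(\xi\cdot\omega)-\sgn(\xi\cdot F)\big)\delta_\xi(\widehat d\,).
\end{equation}

Let $\widehat\omega:=\omega-\sum t_iE_i$ with $1\gg t_1\gg\dots\gg t_r>0$. This class is
admissible, and we may take it off the walls. We claim that $\omega$ can be replaced by
$\widehat\omega$ on the right side of (\ref{hat}). Only classes with $\xi\cdot\omega=0$ and
$\xi^2\ge-\widehat d$ are affected. Write such a class as $\xi=\xi_0+\sum\gamma_iE_i$, where
$\xi_0\in\Pic X$ and $\gamma_i\equiv\epsilon_i\pmod2$. Then
$$
\xi_0^2\ge-d+\sum(\gamma_i^2-\epsilon_i)\ge-d.
$$
As $\omega$ lies on no wall, this forces $\xi_0=0$, and so $c_1\equiv0$ and $d\ge0$. If
$\delta_\xi(\widehat d\,)\ne0$, then Lemma~\ref{beta} (2) gives
$$
\widehat d\le4+\sum(2|\gamma_i|-\gamma_i^2)\le4+\sum\epsilon_i.
$$
Thus $d\in\{0,4\}$, which is excluded. This proves the claim.

Only finitely many $\xi\equiv\widehat c_1$ with $\xi^2\ge-\widehat d$ have different signs on
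$\widehat\omega$ and $F$, by the convergence of (\ref{series}) at $z=0$. So for large $k$ the
admissible class $\omega':=\widehat\omega+kF$ satisfies
$\sgn(\xi\cdot\omega')=\sgn(\xi\cdot F)$ whenever $\xi\equiv\widehat c_1$ and
$\xi^2\ge-\widehat d$.

The space $M_{\omega'}(\widehat c_1,\widehat d\,)$ is empty, by the following standard argument.
A torsion free sheaf with these invariants splits on the generic fibre into line bundles of
different degrees. The larger one extends to a saturated subsheaf $\mathcal A$. The class
$\xi=2c_1(\mathcal A)-\widehat c_1$ has $\xi\cdot F>0$ and $\xi^2\ge-\widehat d$, so
$\mathcal A$ destabilizes. By Theorem~\ref{GNYthm} (1), the right side of (\ref{hat}) therefore
equals $\chi_{\widehat\omega}(\widehat c_1,\widehat d\,)$.

If $d\ge0$, then we finish by applying Theorem~\ref{GNYthm} (2) $r$ times. Suppose that $d<0$
and that $\mathcal E\in M_{\widehat\omega}(\widehat c_1,\widehat d\,)$. No wall separates
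$\widehat\omega$ from $\omega$, so the torsion free sheaf $\sigma_*\mathcal E$ is slope semistable
for $\omega$. By Riemann-Roch, it has
$4c_2-c_1^2=d-4\operatorname{length}(R^1\sigma_*\mathcal E)<0$. This contradicts Bogomolov's
inequality. Hence the moduli space is empty, and (\ref{hat}) is zero.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
If $\xi$ contributes to $\BB^\omega(d)$, then $0\le\xi\cdot\omega\le2N\cdot\omega$, and
(\ref{range}) gives $(\xi-N/2)^2\ge N^2/4-2$. These conditions do not involve $d$. They leave
finitely many $\xi$, locally uniformly in $\omega$, and each of these bounds $d$ by
(\ref{range}). Therefore, for large $d$, the number $\BB^\omega(d)$ vanishes on a neighbourhood
of the given polarization. The first assertion follows from Theorem~\ref{exact}.

Now suppose that $N^2\ge10$ and $d>4$. Since $N\cdot\omega>0$, we have $N\in\mathcal C$, and
$\BB^N(d)=0$ by Lemma~\ref{beta} (4). By hypothesis, only classes with $\xi\cdot N=0$ can
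contribute to $\BB^\omega(d)-\BB^N(d)$ in Lemma~\ref{beta} (3). These have $\xi^2\le0$, so
$\delta_\xi(d)=0$ by Lemma~\ref{beta} (2). Thus $\BB^\omega(d)=0$. \qed

\subsection{Proof of Theorem~\ref{thmB}}
Write $\chi:=\chi(L)$, $\kappa:=\kappa(L)$ and $c_1':=L+K-c_1$. We note that $c_1'\cdot L$ is
even, and that $d\mapsto4-N^2-d$ exchanges the residue classes $-c_1^2$ and $-c_1'^{\,2}$
modulo~$4$.

\smallskip
{\it The degree.} We have $\log\big(f(x,y)/f(-x,-y)\big)=2x+2y+\cdots$. So the term $(a,b)$ of
(\ref{V}) has degree in $d$ at most
$$
\chi(a)+\chi(b)-2=\chi-1-a\cdot b.
$$
Suppose that $a$ and $b$ are nonzero, with $a\cdot L\le b\cdot L$. The Hodge index theorem gives
$a^2\le(a\cdot L)^2/L^2\le a\cdot L/2$, and $a^2<0$ if $a\cdot L=0$. Hence
$a\cdot b=a\cdot L-a^2$ is positive, and it is at least $a\cdot L/2$.

The class $L$ is effective, because $\chi\ge1$ and $K-L$ is not effective. The terms $(L,0)$ and
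$(0,L)$ are equal and do not depend on $c_1$. It follows that
\begin{equation}\label{lead}
V_{c_1}(d)=2^{1+K^2-N^2}\frac{(2d)^{\chi-1}}{(\chi-1)!}+\cdots,\qquad
\deg(V_{c_1}-V_{c_1'})<\chi-\kappa.
\end{equation}
Therefore $P_{c_1}$ is a polynomial, and Theorem~\ref{main} gives part (1). The values
$V_{c_1}(d)$ are integers for all large $d\equiv-c_1^2\pmod4$, and hence for all such $d$. So
$P_{c_1}$ has integer coefficients. Since $d$ moves in steps of $4$, we obtain part (2):
$$
P_{c_1}(1)=2^{1+K^2-N^2}\,8^{\chi-1}=2^{g(L)}.
$$

{\it The duality.} By (\ref{F}) we have $\mathcal F_{4-N^2-d}(x,y)=\mathcal F_d(-x,-y)$. Also,
$\chi(a)+\chi(b)\equiv\chi+1+a\cdot(L+K)\pmod2$. Thus
\begin{equation}\label{dual}
V_{c_1'}(4-N^2-d)=(-1)^{\chi-1}V_{c_1}(d).
\end{equation}
If $4-N^2<d<0$ and $d\equiv-c_1^2\pmod4$, then Theorem~\ref{exact} and Lemma~\ref{beta} give
$$
V_{c_1}(d)=\BB^\omega(d)=\BB^N(d)=0.
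$$
Let $Z_{c_1}(\Lambda)$ be the rational function defined by the sum in (\ref{P}). As $V_{c_1}$ is
a polynomial, the expansion of $Z_{c_1}$ at $\Lambda=\infty$ is $-\sum_{d<0}V_{c_1}(d)\Lambda^d$,
summed over the same residue class. Only terms with $d\le4-N^2$ survive, and so (\ref{dual}) gives
$$
Z_{c_1}(\Lambda)=(-1)^\chi\Lambda^{4-N^2}Z_{c_1'}(1/\Lambda).
$$
Since $4\chi+4-N^2=D$, this is part (3). It also shows that $\deg P_{c_1}\le D$.

\smallskip
{\it The odd moments.} Let $r$ be the least nonnegative residue of $-c_1^2$ modulo $4$. Then
$$
Z_{c_1}(e^h)=V_{c_1}\Big(\frac{\partial}{\partial h}\Big)\frac{e^{rh}}{1-e^{4h}}.
$$
Its principal part at $h=0$ is $V_{c_1}(\partial/\partial h)\big(\frac{-1}{4h}\big)$, whatever the
value of $r$. By (\ref{lead}), we get $P_{c_1}(e^h)-P_{c_1'}(e^h)=O(h^\kappa)$. By part (3), the
substitution $h\mapsto-h$ exchanges $e^{-Dh/2}P_{c_1}(e^h)$ and $e^{-Dh/2}P_{c_1'}(e^h)$. So the
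odd part of each is $O(h^\kappa)$. \qed

\subsection{Proof of Theorem~\ref{thmA}}
Here $N^2=(n+3)^2\ge16$ and $D=n^2-1$, and there are no walls. We take for $P_n$ the polynomial
(\ref{P}) with $c_1=0$. This polynomial depends only on $c_1$ modulo $2$. By Theorem~\ref{thmB},
$Q_n$ equals $P_n$ for odd $n$, and it is the polynomial (\ref{P}) with $c_1=H$ for even $n$.
Parts (3) and (4) follow from the same theorem.

By Theorem~\ref{exact} and Lemma~\ref{beta} (4), we have $V_0(d)=\chi_H(0,d)$ for $d>4$. For even
$n$ we have $V_H(d)=\chi_H(H,d)$ for $d\ge3$, which proves part (2). For part (1) we must still
compute $V_0(0)$ and $V_0(4)$. Lemma~\ref{beta} gives
$$
\BB^H(0)=\tfrac12\beta_0(0)=1,\qquad \BB^H(4)=\tfrac12\beta_0(4)=\tfrac12(N^2+2).
$$
We blow up a point, and we apply Lemma~\ref{cusp} with first Chern class $E$, with $F=H-E$, and
with $J=H$. Since $\delta_\xi(1)=0$, we find that $V_0(0)=1$. For $d=5$, the only classes which
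occur on the right side of (\ref{ruledformula}) are $\pm E$ and $\pm(2H-3E)$. Hence
$$
V_0(4)=\tfrac12(N^2+2)+\tfrac12\delta_{-E}(5)+\delta_{2H-3E}(5).
$$
On the blowup, Lemma~\ref{beta} (1) gives $\beta_E(5)=\beta_{2H-3E}(5)=0$ and
\begin{align*}
\beta_{-E}(5)&=-\big[(1-v)^{N^2+2}\big]_{v}=N^2+2,\\
\beta_{3E-2H}(5)&=\big[(1-u)^{-3}\big]_{u^n}=\tbinom{n+2}2,
\end{align*}
where $N^2$ still denotes $(n+3)^2$. Thus $V_0(4)=\binom{n+2}2$, and part (1) follows.

For odd $n$, the equalities $P_n(0)=1$ and $P_n=Q_n$ show that $\deg p_n=(n^2-1)/4$. For even
$n$, the space $M_H(H,3)$ is the single point given by $T_{\PP^2}(-1)$. So $Q_n$ begins with
$\Lambda^3$, and $\deg p_n=n^2/4-1$. This is part (5). \qed

\subsection{Proof of Theorem~\ref{counter}}
A general pencil of plane quartics has sixteen distinct base points, and all of its members are
irreducible. Let $X$ be the blowup in twelve of these points, and put $A_0:=4H-\sum E_i$. Then
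$$
A_0^2=4,\qquad A_0\cdot K=0,\qquad K^2=-3.
$$
The pencil covers $X$ by irreducible curves of class $A_0$. So $A_0$ has positive degree on every
curve, and it is ample by Nakai's criterion.

The only wall of type $(K,3)$ through $A_0$ is $K^\perp$. Indeed, let
$\xi=\alpha H-\sum\gamma_iE_i$ define such a wall. Then $\alpha$ and the $\gamma_i$ are odd,
$\sum\gamma_i=4\alpha$, and $\sum\gamma_i^2=\alpha^2+3$. The last equation gives $\alpha^2\ge9$,
while the Cauchy-Schwarz inequality gives $\alpha^2\le9$. Equality forces $\xi=\pm K$.

Fix a large integer $k$, and put $A:=kA_0-K$, $\omega:=kA_0+K$ and $L:=2lA$. The rays through
$A$, $\omega$ and $N$ are close to the ray through $A_0$, uniformly in $l\ge1$. Hence these classes
are ample, Theorem~\ref{thmB} applies, and $K^\perp$ is the only wall of type $(K,3)$ which meets
the segment from $\omega$ to $N$. We have $K\cdot\omega=-3$ and $K\cdot N=6l+3$.

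The space $M_\omega(K,3)$ is empty (cf.\ \cite{CH}). A sheaf $\mathcal E$ in it would have
$\chi(\mathcal E)=2$, and so there would be a nonzero map $\mathcal O\to\mathcal E$ or
$\mathcal E\to K$. Either map contradicts semistability, since
$K\cdot\omega<\frac12K\cdot\omega<0$. Theorem~\ref{exact} and Lemma~\ref{beta} now give
$$
V_K(3)=\BB^\omega(3)=\BB^N(3)+\delta_K(3)=\beta_{-K}(3)
=-\big[(1-u)^{-1}\big]_{u^{3l+1}}=-1.
$$
So we may write $P_K=\sum_{j=0}^r\pi_j\Lambda^{3+4j}$ with $\pi_0=-1$, where $r$ is the least even
integer with $3+4r\ge D$. Since $4\chi(L)-D=N^2-4\ge6$, we have $r<\chi(L)$.

Suppose that $\widetilde P=\sum_j\widetilde\pi_j\Lambda^{3+4j}$ also satisfies part (1) of
Conjecture B. Then $\widetilde P-P_K$ is divisible by $(1-\Lambda^4)^{\chi(L)}$. The polynomial
$R(j):=(j-1)(j-2)\cdots(j-r)$ has degree less than $\chi(L)$, and therefore
$$
\sum_j\widetilde\pi_jR(j)=\sum_j\pi_jR(j)=-r!.
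$$
As $r$ is even, $R$ is nonnegative at every integer. Hence some $\widetilde\pi_j$ is negative. \qed

\subsection{Discussion of the identities implied by Theorem~\ref{main}}
For $X=\PP^2$ and $L=nH$, the sum (\ref{V}) has $n+1$ terms. When $n=1$ it reads
$$
V_0(d)=2^{-6}\Big[\frac{(1+x)^{d+14}}{(1-x)^{d-2}}\Big]_{x^2}
=\frac{(d+4)(d+8)}{32}=\binom{d/4+2}{2},
$$
in agreement with $p_1=1$.

The individual terms of (\ref{V}) are usually not integers, so even the simplest values give
identities among theta coefficients. The table lists the terms of $V_0(0)$ for
$a=0,H,\dots,nH$, multiplied by $2^{N^2-K^2}$. In each row they add up to that power of $2$, as
the equality $V_0(0)=1$ requires.

\medskip
\begin{center}
\begin{tabular}{|c||l|c|}\hline
$n$ & terms & sum\\ \hline
$1$ & $64,\ 64$ & $2^7$\\
$2$ & $17710,\ 30116,\ 17710$ & $2^{16}$\\
$3$ & $21518464,\ 45590400,\ 45590400,\ 21518464$ & $2^{27}$\\ \hline
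\end{tabular}
\end{center}

\end{document}
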